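\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsfonts,amsthm,mathpazo,hyperref}

\newtheorem{prop}{Proposition}[section]
\newtheorem{theorem}[prop]{Theorem}
\newtheorem{fact}[prop]{Fact}
\newtheorem{lemma}[prop]{Lemma}
\newtheorem{corollary}[prop]{Corollary}
\newtheorem{claim}[prop]{Claim}
\theoremstyle{definition}
\newtheorem{definition}[prop]{Definition}

\newcommand{\mypar}[1]{\paragraph{#1.}}
\newcommand{\eps}{\varepsilon}
\newcommand{\bits}{\{0,1\}}
\newcommand{\chain}{\textnormal{\textsc{chain}}}
\newcommand{\ip}{\textnormal{\textsc{ip}}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\be}{\mathbf{e}}
\DeclareMathOperator*{\Exp}{\mathbb{E}}
\DeclareMathOperator{\R}{R}
\DeclareMathOperator{\reg}{reg}
\DeclareMathOperator{\Samp}{Samp}
\DeclareMathOperator{\Det}{Det}
\DeclareMathOperator{\Hor}{Hor}
\DeclareMathOperator{\Next}{Next}
\DeclareMathOperator{\hit}{hit}

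\title{\bf A Sharp Lower Bound on the Communication Complexity of\\
Approximate Correlated Equilibria}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
  We show that, for every small fixed $\eps>0$, the communication complexity
  of finding an $\eps$-correlated equilibrium of a two-player $n\times n$ game
  is $(\log n)^{1/(2\eps)\pm O(1)}$, where the $O(1)$ is an absolute constant.
  The same construction shows that $(\log n)^{1/\eps\pm O(1)}$ rounds are
  necessary and sufficient to reach swap regret $\eps$ with $n$ experts.

  In the communication problem, each player knows only his or her own payoff
  matrix. They seek a distribution over pairs of actions under which neither
  can gain more than $\eps$ by deviating as a function of the recommended
  action. Babichenko and Rubinstein (STOC, 2017) asked how many bits this
  takes. Peng and Rubinstein, and independently Dagan, Daskalakis, Fishelson
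  and Golowich (both STOC, 2024), gave protocols of cost
  $(\eps^{-1}\log n)^{O(1/\eps)}$, but the known lower bounds were only
  polynomial in $1/\eps$. We prove that the exponential dependence is
  necessary, even if the players need only sample one pair of actions from an
  equilibrium.

  The proof uses a game whose actions are lists of guesses for a long chain
  of hidden passwords. The passwords can only be discovered one at a time.
  Nevertheless, the player who is further behind in the chain always has a
  deviation whose gain is inversely \emph{logarithmic} in the length of the
  chain.
\end{abstract}

\section{Introduction}\label{sec:intro}

An equilibrium is a more convincing prediction of play if the players can
reach it starting from what they know, which is typically their own payoffs
and nothing else. Communication complexity measures how hard this is. A lower
bound on the number of bits that the players must exchange applies to every
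adaptive procedure at once, whatever its motivation or computational
cost~\cite{CS04,HM10}. For Nash equilibria of two-player $n\times n$ games,
the number of bits is polynomial in $n$ even when a small constant error is
allowed~\cite{BR17,GR18}. Babichenko's survey~\cite{Bab20} describes this
line of work.

This paper concerns correlated equilibria~\cite{Aum74}. These are usually
regarded as the tractable alternative, because simple learning rules converge
to them~\cite{FV97,HM00,BM07}. We determine how the cost of reaching one
depends on the error.

\mypar{The Problem and the Main Result}
Alice holds a payoff matrix $A\in[0,1]^{n\times n}$ and Bob holds a payoff
matrix $B\in[0,1]^{n\times n}$. A distribution $\sigma$ on $[n]\times[n]$ is
an \emph{$\eps$-correlated equilibrium} if, for all maps
$\phi,\psi:[n]\to[n]$,
\[
  \Exp_{(x,y)\sim\sigma}\big[A(\phi(x),y)-A(x,y)\big]\le\eps
  \qquad\text{and}\qquad
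  \Exp_{(x,y)\sim\sigma}\big[B(x,\psi(y))-B(x,y)\big]\le\eps\,.
\]
It matters that all maps are allowed. If one allows only constant maps, or
only maps that change a single action, then standard regret minimization finds
a solution with $\mathrm{poly}(\log n,1/\eps)$ bits (see~\cite{BM07,GR16}).
Our main result shows that no such bound holds for the definition above.
Theorem~\ref{thm:main} gives the precise statement.

\begin{theorem}[Main Theorem, Informal]\label{thm:informal}
  For every small enough fixed $\eps>0$, the communication complexity of
  finding an $\eps$-correlated equilibrium of an $n\times n$ game is
  $(\log n)^{1/(2\eps)\pm O(1)}$.
\end{theorem}

The lower bound holds for randomized protocols, even ones that merely output a
single pair of actions distributed according to an equilibrium. The upper
bound is achieved by a deterministic protocol whose transcript specifies the
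whole distribution. The error may also shrink with $n$: the complexity is
$(\log n)^{\Theta(1/\eps)}$ for all $\eps\ge(\log n)^{-1/7}$. For smaller
$\eps$ we obtain a lower bound of $2^{(\log n)^{1/7}}$, but we do not
determine the complexity in that range.

\mypar{Relation to Prior Work}
Having proved their lower bound for Nash equilibria, Babichenko and
Rubinstein~\cite{BR17} asked about the corresponding question for correlated
equilibria. Two lower bounds followed. Ganor and Karthik~\cite{GK18} showed
that $\Omega(n)$ bits are needed when $\eps$ is a sufficiently small inverse
polynomial in $n$. Ko and Schvartzman~\cite{KS17} proved a bound of
$\Omega(\eps^{-1/2}\log n)$ over a wide range of $\eps$. In the other
direction, the swap regret algorithm of Blum and Mansour~\cite{BM07} yields a
protocol with $\widetilde O(n/\eps^2)$ bits.

A large advance came in 2024. Peng and Rubinstein~\cite{PR24} and Dagan et
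al.~\cite{DDFG24} independently found a multi-scale learning algorithm that
reaches swap regret $\eps$ in $(\eps^{-1}\log n)^{O(1/\eps)}$ rounds, and they
derived protocols of comparable cost. Thus the communication is
polylogarithmic in $n$ for each fixed $\eps$. Both papers also showed that
\emph{online learners} need a number of rounds exponential in a power of
$1/\eps$, provided $n$ is large enough. Daskalakis et al.~\cite{DFGSZ24}
extended this to extensive-form games.

These online bounds do not apply to protocols. An online learner must do well
on a sequence chosen by an adversary, whereas a protocol may explore the game
in any order and then output any equilibrium it likes. To our knowledge, it
has remained open whether $\mathrm{poly}(\log n,1/\eps)$ bits suffice.
Theorem~\ref{thm:informal} shows that they do not. It also shows that, once a
factor of two is saved in the exponent, the multi-scale approach is optimal up
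to an additive constant in the exponent.

\mypar{The Technique}
Every game has an approximate Nash equilibrium with support of size
$O(\eps^{-2}\log n)$~\cite{Alt94,LMM03}, and each player can check such an
equilibrium alone. Our problem therefore has nondeterministic complexity
$O(\eps^{-2}\log^2 n)$, and arguments that only bound the size of
monochromatic rectangles cannot prove more than this. Following~\cite{BR17},
we instead hide a long path in the input, apply a query-to-communication
lifting theorem, and let each action carry the player's share of a few
positions of the input. The difficulty is to design a game whose approximate
\emph{correlated} equilibria must reach the end of the path.

Two natural games fail, for opposite reasons. In the first, each player is
paid for being exactly one step ahead of the other. This hides the path well,
but on a path of length $T$ the uniform distribution over adjacent pairs is an
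$O(1/T)$-correlated equilibrium. In the second, each player is paid for being
anywhere ahead. Now every approximate equilibrium is concentrated at the end,
but a player's payoffs against the very first position already reveal the
whole path.

Our game combines the useful features of both. Each time $t<T=k^d$ has a
secret password, and the times are the leaves of a $k$-ary tree of depth $d$.
Tree-structured reward sequences also underlie the online lower bounds
of~\cite{PR24,DDFG24}. What is new here is that an action is a \emph{list} of
guessed passwords, which a deviation can extend while keeping almost all of
its earlier value. The \emph{progress} of a list is the latest time whose
password it contains. If the opponent has progress $t$, a player earns a point
for each of the $d$ tree intervals containing $t+1$ whose first password is on
her list. These payoffs disclose no password beyond time $t+1$, so the path
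stays hidden.

On the other hand, the times later than a player's own progress form a union
of at most $kd$ tree intervals. If she writes their first passwords into a
random part of her list, she earns an extra point against \emph{every}
opponent who is level with her or ahead of her, and she loses almost nothing.
She may be unable to find this deviation, but an equilibrium must withstand it
regardless. For every pair of actions, at least one of the two players is not
ahead of the other. Hence the two regrets add up to about $1/d$ unless the end
of the chain is reached. Lists with $k$ close to $\log n$ fit into an action,
and this gives the bound $k^d\approx(\log n)^{1/(2\eps)}$.

\mypar{Online Learning and Other Consequences}
Our lists also give a short proof that reaching swap regret $\eps$ with $n$
experts takes $(\log n)^{1/\eps-O(1)}$ rounds, even against an oblivious
adversary (Theorem~\ref{thm:swap}). This matches the algorithm
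of~\cite{PR24,DDFG24}, including the leading constant in the exponent. The
lower bounds in those papers have the form $\exp(\eps^{-c})$ for constants
$c<1$, although they have the advantage of holding for smaller $n$. The main
theorem also bounds the convergence time of all uncoupled dynamics, whether or
not they are based on regret. We discuss these matters in
Section~\ref{sec:related}.

\section{Lifting, Deviation Certificates, and the Main Theorem}
\label{sec:main}

\subsection{Preliminaries}

Logarithms are to base $2$. For a game $(A,B)$ and a distribution $\sigma$ on
pairs of actions, let
\[
  \reg_A(\sigma)=\max_{\phi}\Exp_{\sigma}\big[A(\phi(x),y)-A(x,y)\big]\,,
  \qquad
  \reg_B(\sigma)=\max_{\psi}\Exp_{\sigma}\big[B(x,\psi(y))-B(x,y)\big]\,.
\]
Both are convex functions of $\sigma$, so the $\eps$-correlated equilibria
form a convex set.

We use two measures of complexity, each counting bits in the worst case over
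all $n\times n$ games.
\begin{itemize}
  \item $\Det_\eps(n)$ is the least cost of a deterministic protocol whose
  transcript always determines an $\eps$-correlated equilibrium.
  \item $\Samp_\eps(n)$ is the least cost of a public-coin protocol in which
  Alice outputs an action $x$ and Bob outputs an action $y$, with the
  following guarantee. For each game there is an event of probability at least
  $2/3$, conditioned on which the law of $(x,y)$ is an $\eps$-correlated
  equilibrium.
\end{itemize}
If the transcript and public coins of a protocol determine an equilibrium with
probability at least $2/3$, the players can sample from it for free. By
convexity, the usual randomized complexity therefore lies between
$\Samp_\eps(n)$ and $\Det_\eps(n)$.

\begin{fact}\label{fact:mono}
  $\Samp_\eps(n)$ is nonincreasing in $\eps$ and nondecreasing in $n$.
\end{fact}
\begin{proof}
  The first assertion is clear. For the second, let $n'\ge n$, fix a
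  surjection $\pi:[n']\to[n]$, and enlarge the game by setting
  $A'(x,y)=A(\pi(x),\pi(y))$ and $B'(x,y)=B(\pi(x),\pi(y))$. For every map
  $\phi$ on $[n]$ there is a map $\phi'$ on $[n']$ with
  $\pi\circ\phi'=\phi\circ\pi$. Hence $\pi\times\pi$ takes $\eps$-correlated
  equilibria of $(A',B')$ to $\eps$-correlated equilibria of $(A,B)$.
\end{proof}

\subsection{From Queries to Communication}

For a partial Boolean function $F$ on $\bits^L$, let $\R^{\rm dt}_\delta(F)$
be its randomized query complexity with error $\delta$. For a partial
two-party function $f$, let $\R_\delta(f)$ be its public-coin communication
complexity with error $\delta$. Write $\ip_b$ for the inner product modulo $2$
of two $b$-bit strings. In the problem $F\circ\ip_b$, Alice holds
$\alpha\in(\bits^b)^L$, Bob holds $\beta\in(\bits^b)^L$, and they must compute
$F(z)$, where $z_i=\ip_b(\alpha_i,\beta_i)$.

We use the following weakened form of the randomized lifting theorem of
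Chattopadhyay et al.~\cite{CFKMP21}. Their theorem applies to all search
problems and to all gadgets of exponentially small discrepancy, and it builds
on work of G\"o\"os, Pitassi and Watson~\cite{GPW20}.

\begin{theorem}[\cite{CFKMP21}]\label{thm:lift}
  There is a constant $c_0\ge1$ such that, for every $L\ge2$, every partial
  Boolean function $F$ on $\bits^L$, and $b=\lceil c_0\log L\rceil$,
  \[
    \R_{1/4}(F\circ\ip_b)~\ge~\R^{\rm dt}_{1/3}(F)/c_0-c_0\,.
  \]
\end{theorem}

\subsection{Deviation Certificates}

To show that all approximate equilibria put weight on a certain set, we
exhibit one random deviation for each player and bound the sum of the two
gains pointwise. This is the familiar linear programming dual of correlated
equilibrium~\cite{HS89,NM90}. The next definition packages it for use in a
reduction.

\begin{definition}\label{def:pres}
  Let $f$ be a partial Boolean function of Alice's input $\alpha$ and Bob's
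  input $\beta$. An \emph{$(n,h,\gamma)$-presentation} of $f$ consists of
  matrices $A^\alpha,B^\beta\in[0,1]^{n\times n}$, together with a
  deterministic protocol of cost at most $h$, called the \emph{checker}, in
  which Alice holds $\alpha$ and an action $x$, and Bob holds $\beta$. For
  each $(\alpha,\beta)$ in the domain of $f$, there must exist a set
  $W\subseteq[n]$ and random maps $\Phi,\Psi:[n]\to[n]$ with the following
  properties.
  \begin{enumerate}
    \item The checker outputs either $f(\alpha,\beta)$ or ``?''. It outputs
    $f(\alpha,\beta)$ whenever $x\in W$.
    \item For all $x,y\in[n]$,
    \begin{equation}\label{eq:cert}
      \Exp_\Phi\big[A^\alpha(\Phi(x),y)-A^\alpha(x,y)\big]
      +\Exp_\Psi\big[B^\beta(x,\Psi(y))-B^\beta(x,y)\big]
      ~\ge~\gamma\cdot\mathbf 1[x\notin W]\,.
    \end{equation}
  \end{enumerate}
\end{definition}

The set $W$ and the maps $\Phi,\Psi$ may depend on both inputs, and the
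players never compute them.

\begin{theorem}\label{thm:method}
  If $f$ has an $(n,h,\gamma)$-presentation and $2\eps<\gamma$, then
  \[
    \R_{1/4}(f)~\le~
    \Big\lceil\frac{3}{1-2\eps/\gamma}\Big\rceil\cdot\big(\Samp_\eps(n)+h\big)\,.
  \]
\end{theorem}
\begin{proof}
  Let $\sigma$ be any distribution on pairs of actions in the game
  $(A^\alpha,B^\beta)$. Taking the expectation of~\eqref{eq:cert} under
  $\sigma$ gives
  \begin{equation}\label{eq:sum}
    \gamma\cdot\Pr_\sigma[x\notin W]~\le~\reg_A(\sigma)+\reg_B(\sigma)\,.
  \end{equation}
  Thus every $\eps$-correlated equilibrium has
  $\Pr[x\in W]\ge\theta:=1-2\eps/\gamma$.

  To compute $f$, the players form their matrices without communicating, run a
  sampling protocol, and run the checker on Alice's output. The checker never
  gives a wrong answer, and it gives the right one with probability at least
  $2\theta/3$. After $\lceil3/\theta\rceil$ independent repetitions, the
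  probability that they have seen only ``?'' is at most $e^{-2}<1/4$.
\end{proof}

\subsection{Application to a Chain of Passwords: the Main Theorem}
\label{sec:chain}

Fix integers $k\ge2$ and $d\ge1$, and put $T=k^d$. A \emph{time} is an element
of $\{0,\ldots,T-1\}$, written in base $k$ with $d$ digits. For a time $s$ and
$\ell\in[d]$, let $s|_\ell$ be the time obtained by keeping the $\ell$ most
significant digits of $s$ and replacing the others with zeros. In particular
$s|_\ell\le s$ and $s|_d=s$. We also write $t^+=\min\{t+1,T-1\}$.

Given an integer $N$, a \emph{password sequence} is a tuple
$w=(w_0,\ldots,w_{T-1})$ of elements of $\{0,\ldots,N-1\}$ with $w_0=0$. A
\emph{cell} is a pair $(t,v)$, where $t$ is a time and
$v\in\{0,\ldots,N-1\}$. The cell is \emph{genuine} if $v=w_t$.

\begin{definition}\label{def:chain}
  Let $N$ be the least power of two with $N\ge8T$. The \emph{table} $z^w$ of a
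  password sequence $w$ stores a record of $1+d\log N$ bits for each cell. The
  record of a genuine cell $(t,w_t)$ is
  \[
    \big(1,\;w_{s|_1},\ldots,w_{s|_d}\big)\,,\qquad\text{where }s=t^+\,.
  \]
  All other records are zero. We call the first bit of a record its
  \emph{flag}. The partial function $\chain_{k,d}$ is defined on tables by
  $\chain_{k,d}(z^w)=w_{T-1}\bmod2$.
\end{definition}

A table has $L=TN(1+d\log N)$ bits. The block length in
Theorem~\ref{thm:lift} is therefore $b=O(d\log k)$. We let
$f_{k,d}=\chain_{k,d}\circ\ip_b$.

The lower bound rests on two lemmas. The first says that the chain must be
followed step by step. The second is the heart of the paper and is proved in
Section~\ref{sec:lists}.

\begin{lemma}\label{lem:query}
  $\R^{\rm dt}_{1/3}(\chain_{k,d})\ge k^d-1$.
\end{lemma}
\begin{proof}
  Choose $w_1,\ldots,w_{T-1}$ independently and uniformly. It suffices to show
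  that a deterministic algorithm that reads at most $T-2$ entire records is
  correct with probability less than $2/3$.

  Consider a \emph{masked} run of the algorithm, in which the $i$th query, to
  a cell $(t,v)$, is answered correctly if $t<i$ and with the zero record if
  $t\ge i$. The record of a cell with time $t$ depends only on passwords of
  times at most $t+1$. By induction, the first $i$ answers in the masked run
  are determined by $w_0,\ldots,w_i$. Consequently the output of the masked
  run is independent of $w_{T-1}$, and it is correct with probability $1/2$.

  The real run agrees with the masked run unless, for some $i$, the $i$th
  query of the masked run is a genuine cell $(t,v)$ with $t\ge i$. That query
  is determined by $w_0,\ldots,w_{i-1}$, so for each $i$ this happens with
  probability at most $1/N$. The real run is therefore correct with
  probability at most $1/2+T/N\le5/8$.
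\end{proof}

\begin{lemma}\label{lem:game}
  There is an absolute constant $C_1\ge1$ such that, for all $k\ge2$ and
  $d\ge1$, the function $f_{k,d}$ has an $(n_0,h,\gamma)$-presentation with
  \[
    \log n_0\le C_1kd^6\log^2k\,,\qquad h\le\log n_0+3\,,\qquad
    \gamma=\frac{2d+3}{(2d+4)(d+1)}\,.
  \]
\end{lemma}

\begin{theorem}[Main Theorem]\label{thm:main}
  There are absolute constants $C,\eps_0>0$ such that the following holds. Let
  $0<\eps\le\eps_0$ and $n\ge4$ satisfy $\eps^6\log n\ge C(\log\log n)^2$.
  Then
  \[
    \left(\frac{\eps^6\log n}{C(\log\log n)^2}\right)^{\frac1{2\eps}-3}
    ~\le~\Samp_\eps(n)~\le~\Det_\eps(n)~\le~
    \left(\frac{C\log n}{\eps^4}\right)^{\frac1{2\eps}+4}.
  \]
\end{theorem}
\begin{proof}
  The upper bound is Corollary~\ref{cor:upper}. For the lower bound, take
  $C\ge3C_1$ and set
  \[
    \lambda=\frac{\eps^6\log n}{C(\log\log n)^2}\ge1\,,\qquad
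    k=\lceil2\lambda\rceil\,,\qquad
    d=\Big\lfloor\frac1{2\eps}\Big\rfloor-2\,.
  \]
  Then $2\le k\le3\lambda\le\log n$ and $d\le1/\eps$. Hence the presentation
  given by Lemma~\ref{lem:game} has
  \[
    \log n_0~\le~3C_1\lambda\,\eps^{-6}(\log\log n)^2~\le~\log n\,.
  \]
  Since $2\eps\le1/(d+2)$, we have $2\eps/\gamma\le(2d+2)/(2d+3)$. The number
  of repetitions in Theorem~\ref{thm:method} is thus at most $3(2d+3)$.
  Combining that theorem with Theorem~\ref{thm:lift}, Lemma~\ref{lem:query}
  and Fact~\ref{fact:mono}, we get
  \[
    \frac{k^d-1}{c_0}-c_0~\le~\R_{1/4}(f_{k,d})
    ~\le~3(2d+3)\big(\Samp_\eps(n)+\log n_0+3\big)\,.
  \]
  Now $\log n_0\le C_1k^3d^6$, whereas $k^d\ge2^{d-3}k^3$. If $\eps_0$ is
  small enough, then $d$ is large, and the last display gives
  \[
    \Samp_\eps(n)~\ge~\frac{k^d}{20c_0d}~\ge~\Big(\frac k2\Big)^d
    ~\ge~\lambda^{\frac1{2\eps}-3}\,.\qedhere
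  \]
\end{proof}

\begin{corollary}\label{cor:regimes}
  For all large enough $n$, both $\Samp_\eps(n)$ and $\Det_\eps(n)$ are
  $(\log n)^{\Theta(1/\eps)}$ when $(\log n)^{-1/7}\le\eps\le\eps_0$, and both
  are at least $2^{(\log n)^{1/7}}$ when $\eps\le(\log n)^{-1/7}$. In
  particular, there is no protocol of cost $\mathrm{poly}(\log n,1/\eps)$.
\end{corollary}
\begin{proof}
  In the first range, the bases of both bounds in Theorem~\ref{thm:main} are
  $(\log n)^{\Theta(1)}$. For the second range, apply the theorem with
  $\eps=(\log n)^{-1/7}$ and use Fact~\ref{fact:mono}.
\end{proof}

\section{An Inequality for Lists of Passwords}\label{sec:lists}

This section proves Lemma~\ref{lem:game}. We first study lists of cells for a
fixed password sequence $w$, with no reference to communication. We then turn
lists into the actions of a game.

\subsection{Improving a List}\label{sec:improve}

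The results of this subsection hold for every value of $N$. We start with the
usual decomposition of a suffix into tree intervals.

\begin{claim}\label{clm:cover}
  For every time $t$ there is a set $\Next(t)$ of at most $kd$ times, all
  larger than $t$, such that every time $s>t$ has $s|_\ell\in\Next(t)$ for
  some $\ell\in[d]$.
\end{claim}
\begin{proof}
  Let $\Next(t)$ consist of the times obtained from $t$ by increasing one
  digit and replacing all less significant digits with zeros. Given $s>t$,
  take $\ell$ to be the first position in which $s$ and $t$ differ.
\end{proof}

Put
\[
  q=4d(d+2)\qquad\text{and}\qquad m=qkd\,.
\]
A \emph{list} is a sequence of cells $\bc=(c_0,c_1,\ldots,c_m)$ with
$c_0=(0,0)$. The slots $1,\ldots,m$ are divided once and for all into $q$
\emph{groups} of $kd$ slots each. The \emph{progress} $\tau(\bc)$ is the
largest time of a genuine cell in $\bc$. It is well defined because $c_0$ is
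genuine.

A \emph{target} is a sequence $\be$ of at most $d$ cells, possibly with
repetitions. Let $\hit(\bc,\be)$ be the number of indices $\ell$ for which
$e_\ell$ occurs in $\bc$. The \emph{true target} of a time $s$ is
\[
  \be(s)~=~\big((s|_1,w_{s|_1}),\ldots,(s|_d,w_{s|_d})\big)\,.
\]
For $j\in[q]$, let $\bc^{(j)}$ be the list obtained from $\bc$ by overwriting
group $j$ with the genuine cells of the times in $\Next(\tau(\bc))$. Any
remaining slots of that group are filled with $(0,0)$.

The point of the next lemma is that $\bc^{(j)}$ does not depend on the target,
and yet it improves on $\bc$ against all later times simultaneously.

\begin{lemma}\label{lem:improve}
  Let $j$ be uniform in $[q]$. For every list $\bc$ and every target $\be$,
  \[
    \Exp_j\big[\hit(\bc^{(j)},\be)\big]-\hit(\bc,\be)~\ge~-d/q\,.
  \]
  If $\be=\be(s)$ for some $s>\tau(\bc)$, then the left-hand side is at least
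  $1-d/q$.
\end{lemma}
\begin{proof}
  For each index $\ell$ such that $e_\ell$ occurs in $\bc$, fix one slot
  containing it. That slot is overwritten with probability at most $1/q$. So
  the expected number of indices that are hit by $\bc$ but not by $\bc^{(j)}$
  is at most $d/q$.

  Now suppose that $\be=\be(s)$ with $s>\tau(\bc)$. By
  Claim~\ref{clm:cover}, there is an index $\ell$ with
  $s|_\ell\in\Next(\tau(\bc))$. The cell $e_\ell$ is genuine and its time
  exceeds $\tau(\bc)$, so it does not occur in $\bc$. It does occur in
  $\bc^{(j)}$, for every $j$.
\end{proof}

\subsection{The Game}

Let $\alpha$ and $\beta$ be inputs to $f_{k,d}$. For a cell $c$, let
$\alpha_c$ be the tuple of Alice's blocks that correspond to the bits in the
record of $c$, and define $\beta_c$ likewise. We call $\alpha_c$ and $\beta_c$
the players' \emph{shares} of $c$. Applying $\ip_b$ to the two shares, block
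by block, yields the record of $c$.

\mypar{Actions}
An action of either player consists of a list $\bc$ and, for each
$i\in\{0,\ldots,m\}$, a \emph{report} $\rho_i$, which is a string of the same
length as a share. We write $\bc(x)$ for the list in an action $x$. An action
of Alice is \emph{truthful} if $\rho_i=\alpha_{c_i}$ for all $i$. An action of
Bob is truthful if $\rho_i=\beta_{c_i}$ for all $i$.

There are $m+1=O(kd^3)$ slots. Each holds a cell of $O(d\log k)$ bits and a
report of $(1+d\log N)\,b=O(d^3\log^2k)$ bits. The number $n_0$ of actions
therefore satisfies $\log n_0=O(kd^6\log^2k)$.

\mypar{Payoffs}
Given an action $y$ of Bob, Alice derives a target $\be_A(y)$ as follows. For
each cell in Bob's list, she combines his report with her own share of that
cell to obtain a purported record. If none of these records has flag $1$, the
target is empty. Otherwise, among the slots whose record has flag $1$, she
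takes the first one whose cell has the largest time. Let $t$ be that time, let
$(1,v_1,\ldots,v_d)$ be the record, and let $s=t^+$. She sets
\[
  \be_A(y)~=~\big((s|_1,v_1),\ldots,(s|_d,v_d)\big)\,.
\]
Bob derives a target $\be_B(x)$ from Alice's action $x$ in the same way, using
his own shares. The payoffs are
\begin{align*}
  A^\alpha(x,y)&~=~\frac{\hit(\bc(x),\be_A(y))+\mathbf 1[x\text{ is truthful}]}{d+1}\,,\\
  B^\beta(x,y)&~=~\frac{\hit(\bc(y),\be_B(x))+\mathbf 1[y\text{ is truthful}]}{d+1}\,.
\end{align*}
These lie in $[0,1]$. As required, the first matrix depends only on $\alpha$
and the second only on $\beta$.

From now on, suppose that $(\alpha,\beta)$ encodes a table $z^w$, and
abbreviate $\tau(\bc(x))$ to $\tau(x)$. If an action is truthful, the opponent
reconstructs the actual records of its cells, and the flagged cells are
exactly the genuine ones. By Definition~\ref{def:chain}, it follows that
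\begin{equation}\label{eq:target}
  \be_A(y)=\be(\tau(y)^+)\ \text{ for truthful }y\,,\qquad
  \be_B(x)=\be(\tau(x)^+)\ \text{ for truthful }x\,.
\end{equation}

\subsection{The Certificate}

Call an action \emph{finished} if it is truthful and has progress $T-1$.
Alice's random deviation $\Phi$ is defined by choosing $j\in[q]$ uniformly. It
leaves finished actions unchanged, and it maps any other action $x$ to the
truthful action with list $\bc(x)^{(j)}$. Bob's deviation $\Psi$ is defined in
the same way. We measure the gains in units of $1/(d+1)$:
\begin{align*}
  g_A(x,y)&~=~(d+1)\Exp_\Phi\big[A^\alpha(\Phi(x),y)-A^\alpha(x,y)\big]\,,\\
  g_B(x,y)&~=~(d+1)\Exp_\Psi\big[B^\beta(x,\Psi(y))-B^\beta(x,y)\big]\,.
\end{align*}

\begin{theorem}\label{thm:ineq}
  If $x$ and $y$ are both finished, then $g_A(x,y)+g_B(x,y)=0$. For every
  other pair of actions,
  \[
    g_A(x,y)+g_B(x,y)~\ge~1-2d/q\,.
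  \]
\end{theorem}
\begin{proof}
  The first assertion holds because neither action is changed.

  For the second, note that Alice's target $\be_A(y)$ is not affected by her
  deviation, and that $\Phi(x)$ is always truthful. The first part of
  Lemma~\ref{lem:improve} thus shows that $g_A(x,y)\ge-d/q$ for all $x$ and
  $y$. Likewise $g_B(x,y)\ge-d/q$. It remains to show that one of the two
  gains is at least $1-d/q$.

  Suppose first that one of the actions, say $x$, is not truthful. Then
  Alice's deviation earns the point for truthfulness, while her expected
  number of hits drops by at most $d/q$. So $g_A(x,y)\ge1-d/q$.

  Suppose now that both actions are truthful. By symmetry, we may assume that
  $\tau(x)\le\tau(y)$. Since they are not both finished, $\tau(x)<T-1$. Hence
  \[
    \tau(y)^+~=~\min\{\tau(y)+1,\,T-1\}~>~\tau(x)\,.
  \]
  By~\eqref{eq:target}, Alice faces the true target of a time later than her
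  own progress. The second part of Lemma~\ref{lem:improve} gives
  $g_A(x,y)\ge1-d/q$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:game}]
  We use the game above, and we let $W$ be the set of Alice's finished
  actions. Theorem~\ref{thm:ineq} implies~\eqref{eq:cert} with
  \[
    \gamma~=~\frac{1-2d/q}{d+1}~=~\frac{2d+3}{(2d+4)(d+1)}\,.
  \]
  In the checker, Alice sends the truthful action that has the same list as
  $x$. From it Bob reconstructs the actual records of all the listed cells. If
  some listed cell $(T-1,v)$ has flag $1$, then $v=w_{T-1}$, and he announces
  $v\bmod2$. Otherwise he announces ``?''. The checker is never wrong, it
  answers whenever $x\in W$, and it uses at most $\lceil\log n_0\rceil+2$
  bits.
\end{proof}

\section{A Matching Protocol, Related Results and Generalizations}
\label{sec:related}

The lower bound charges each step of the chain to whichever player is behind,
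and so it controls the \emph{sum} of the two regrets. This is the source of
the factor $2$ in the exponent. We now show that this factor is correct, by
making one of the two regrets vanish.

The protocol and its telescoping analysis are those of the multi-scale
algorithm in~\cite{PR24,DDFG24}. We add two standard ingredients: Alice's
strategies are sparsified as in~\cite{Alt94,LMM03}, and Bob plays best
responses instead of learning. We use the following guarantee for the
exponential weights algorithm~\cite[Theorem~2.2]{CL06}. Over $M$ steps, it
deterministically chooses distributions $p_i$ on $[n]$, each before seeing the
reward vector $r_i\in[0,1]^n$, in such a way that
\begin{equation}\label{eq:hedge}
  \frac1M\sum_{i=1}^M\langle p_i,r_i\rangle
  ~\ge~\max_{x\in[n]}\frac1M\sum_{i=1}^Mr_i(x)-\sqrt{\frac{\ln n}{2M}}\,.
\end{equation}

\begin{lemma}\label{lem:onesided}
  Let $n\ge2$ and $0<\delta\le1$. There is a deterministic protocol of cost at
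  most $(C_2\delta^{-4}\log n)^{1/\delta+4}$, where $C_2$ is an absolute
  constant, whose transcript determines a distribution $\sigma$ with
  $\reg_A(\sigma)\le\delta$ and $\reg_B(\sigma)=0$.
\end{lemma}
\begin{proof}
  Put $H=\lceil1/\delta\rceil+1$, $\eta=\delta^2/4$ and
  $M=\lceil\eta^{-2}\ln(2n)\rceil$. The protocol has $M^H$ rounds. For
  $0\le\ell\le H$, divide the rounds into $M^\ell$ consecutive intervals of
  equal length, which we call the intervals of level $\ell$. Bob will choose
  an action $y_t$ in each round $t$. For an interval $I$, let $r_I$ be the
  average of the columns $A(\cdot,y_t)$ over $t\in I$.

  For each interval of level less than $H$, Alice runs a separate copy of
  exponential weights. Its $M$ steps correspond to the $M$ subintervals $I$ on
  the next level, and its reward vectors are the corresponding $r_I$. In this
  way she obtains a distribution $p_I$ at the start of each interval $I$ of
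  level at least $1$. She then sends Bob a multiset of $M$ actions whose
  empirical distribution $\tilde p_I$ satisfies
  \begin{equation}\label{eq:sparse}
    \langle\tilde p_I,A(\cdot,y)\rangle~\ge~\langle p_I,A(\cdot,y)\rangle-\eta
    \qquad\text{for all }y\in[n]\,.
  \end{equation}
  Such a multiset exists: by Hoeffding's inequality, $M$ independent samples
  from $p_I$ violate~\eqref{eq:sparse} with probability at most
  $ne^{-2M\eta^2}<1$.

  In round $t$, let $\bar p_t$ be the average of $\tilde p_I$ over the $H$
  intervals of levels $1,\ldots,H$ that contain $t$. Bob knows $\bar p_t$, and
  he announces a best response $y_t$ to it. The output $\sigma$ is the law of
  $(x,y_t)$, where $t$ is a uniformly random round and $x\sim\bar p_t$. Since
  every $y_t$ is a best response, $\reg_B(\sigma)=0$.

  To bound Alice's regret, let $V_\ell$ be the average of $\max_xr_I(x)$ over
  the intervals $I$ of level $\ell$. Whatever map she applies to her
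  recommendation, her expected payoff is at most
  $\frac1H\sum_{\ell=1}^HV_\ell$. By~\eqref{eq:hedge} and~\eqref{eq:sparse},
  the average of $\langle\tilde p_I,r_I\rangle$ over the intervals of level
  $\ell\ge1$ is at least $V_{\ell-1}-2\eta$. Therefore
  \begin{equation}\label{eq:telescope}
    \reg_A(\sigma)~\le~\frac{V_H-V_0}{H}+2\eta
    ~\le~\frac{\delta}{1+\delta}+\frac{\delta^2}2~\le~\delta\,.
  \end{equation}
  There are at most $2M^H$ intervals, so the players send at most
  $3M^{H+1}\lceil\log n\rceil$ bits. The stated bound follows because
  $M=O(\delta^{-4}\log n)$ and $H+1\le1/\delta+3$.
\end{proof}

\begin{corollary}\label{cor:upper}
  For $n\ge2$ and $0<\eps\le1/2$, we have
  $\Det_\eps(n)\le(C\eps^{-4}\log n)^{1/(2\eps)+4}$, where $C$ is an absolute
  constant.
\end{corollary}
\begin{proof}
  Apply Lemma~\ref{lem:onesided} with $\delta=2\eps$, and then apply it again
  with the roles of the players exchanged. By convexity, both regrets of the
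  average of the two distributions are at most $\eps$.
\end{proof}

\subsection{The Horizon Needed for Small Swap Regret}

In round $s$ of the experts problem, a learner chooses a distribution $p_s$ on
$[n]$ and is then shown a reward vector $r_s\in[0,1]^n$. Her \emph{swap
regret} after $S$ rounds is
\[
  \max_{\phi:[n]\to[n]}\ \frac1S\sum_{s=1}^S\
  \Exp_{x\sim p_s}\big[r_s(\phi(x))-r_s(x)\big]\,.
\]
Let $\Hor_\eps(n)$ be the least $S\ge1$ for which some learner, possibly
randomized, has expected swap regret at most $\eps$ on every fixed sequence of
$S$ reward vectors.

\begin{theorem}\label{thm:swap}
  There is an absolute constant $C'$ such that, whenever $0<\eps\le1/2$,
  $n\ge4$ and $\eps^4\log n\ge2C'\log\log n$,
  \[
    \left(\frac{\eps^4\log n}{C'\log\log n}\right)^{\frac1\eps-2}
    ~\le~\Hor_\eps(n)~\le~
    \left(\frac{C'\log n}{\eps^4}\right)^{\frac1\eps+2}.
  \]
\end{theorem}
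\begin{proof}
  The upper bound is achieved by the algorithm of~\cite{PR24,DDFG24}.
  Explicitly, the learner follows Alice's strategy from
  Lemma~\ref{lem:onesided} with $\delta=\eps$, using $p_I$ in place of
  $\tilde p_I$. The calculation~\eqref{eq:telescope} then applies to any
  reward sequence of length $M^H$.

  For the lower bound, let $d=\lfloor1/\eps\rfloor-1$ and
  $k=\lceil\eps^4\log n/(C'\log\log n)\rceil$. The experts are the lists of
  Section~\ref{sec:improve}, with $N=mq$. There are $(TN)^m$ lists, and
  $m\log(TN)=O(kd^4\log k)$, which is at most $\log n$ if $C'$ is large
  enough. As in Fact~\ref{fact:mono}, we duplicate experts to obtain exactly
  $n$ of them.

  Fix any horizon $S\le k^d-1$. Choose $w_1,\ldots,w_{T-1}$ independently and
  uniformly, and let
  \[
    r_s(\bc)~=~\hit(\bc,\be(s))/d\qquad(s=1,\ldots,S)\,.
  \]
  The vectors $r_1,\ldots,r_{s-1}$ are determined by $w_0,\ldots,w_{s-1}$. A
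  list $\bc$ drawn from $p_s$ is therefore independent of
  $w_s,\ldots,w_{T-1}$, and so $\Pr[\tau(\bc)\ge s]\le m/N=1/q$. By
  Lemma~\ref{lem:improve}, the map $\bc\mapsto\bc^{(j)}$, for uniform $j$, has
  in every round an expected gain of at least
  \[
    \frac1d\Big(1-\frac1q-\frac dq\Big)~\ge~\frac1d-\frac2q
    ~>~\frac1{d+1}~\ge~\eps\,.
  \]
  Hence there is a fixed $w$ on which the expected swap regret exceeds $\eps$.
  It follows that $\Hor_\eps(n)\ge k^d$. Since $d\ge1/\eps-2$, this proves the
  lower bound.
\end{proof}

\subsection{Unequal Errors, Uncoupled Dynamics, and Smaller Errors}

The two players may have different tolerances, in which case only their sum
matters.

\begin{prop}
  Let $\eps_A,\eps_B\ge0$ satisfy $\eps_A+\eps_B=2\eps$. Under the hypotheses
  of Theorem~\ref{thm:main}, its bounds also hold for the problem of finding
  $\sigma$ with $\reg_A(\sigma)\le\eps_A$ and $\reg_B(\sigma)\le\eps_B$.
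\end{prop}
\begin{proof}
  The lower bound uses the regrets only through their sum,
  in~\eqref{eq:sum}. For the upper bound, mix the two distributions in the
  proof of Corollary~\ref{cor:upper} with weights $\eps_A/(2\eps)$ and
  $\eps_B/(2\eps)$.
\end{proof}

Next, consider any uncoupled dynamics in which each player chooses an action
in each round, knowing only his or her own payoff matrix and the past play.
Simulating $S$ rounds costs $2S\lceil\log n\rceil$ bits. So if, in every game,
the empirical distribution of play after $S$ rounds is an $\eps$-correlated
equilibrium with probability at least $2/3$, then
$S\ge\Samp_\eps(n)/(2\lceil\log n\rceil)$. For small fixed $\eps$, this is
$(\log n)^{1/(2\eps)-O(1)}$ rounds.

Finally, an action in our game has $\mathrm{poly}(d)$ bits even when $k=2$.
This is why Corollary~\ref{cor:regimes} stops at $2^{(\log n)^{1/7}}$. We have
not tried to optimize the constant $1/7$. We leave open whether
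$n^{\Omega(1)}$ bits are needed for some $\eps=1/\mathrm{polylog}(n)$.

{\small
\begin{thebibliography}{CFKMP21}

\bibitem[Alt94]{Alt94}
I.~Alth\"ofer.
On sparse approximations to randomized strategies and convex combinations.
\emph{Linear Algebra Appl.}, 199, 1994.

\bibitem[Aum74]{Aum74}
R.~J. Aumann.
Subjectivity and correlation in randomized strategies.
\emph{J. Math. Econom.}, 1(1), 1974.

\bibitem[Bab20]{Bab20}
Y.~Babichenko.
Informational bounds on equilibria (a survey).
\emph{ACM SIGecom Exchanges}, 17(2), 2020.

\bibitem[BM07]{BM07}
A.~Blum and Y.~Mansour.
From external to internal regret.
\emph{J. Mach. Learn. Res.}, 8, 2007.

\bibitem[BR17]{BR17}
Y.~Babichenko and A.~Rubinstein.
Communication complexity of approximate Nash equilibria.
In \emph{Proc. STOC}, 2017.

\bibitem[CFKMP21]{CFKMP21}
A.~Chattopadhyay, Y.~Filmus, S.~Koroth, O.~Meir, and T.~Pitassi.
Query-to-communication lifting using low-discrepancy gadgets.
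\emph{SIAM J. Comput.}, 50(1), 2021.

\bibitem[CL06]{CL06}
N.~Cesa-Bianchi and G.~Lugosi.
\emph{Prediction, Learning, and Games}.
Cambridge University Press, 2006.

\bibitem[CS04]{CS04}
V.~Conitzer and T.~Sandholm.
Communication complexity as a lower bound for learning in games.
In \emph{Proc. ICML}, 2004.

\bibitem[DDFG24]{DDFG24}
Y.~Dagan, C.~Daskalakis, M.~Fishelson, and N.~Golowich.
From external to swap regret 2.0: An efficient reduction for large action
spaces.
In \emph{Proc. STOC}, 2024.

\bibitem[DFGSZ24]{DFGSZ24}
C.~Daskalakis, G.~Farina, N.~Golowich, T.~Sandholm, and B.~H. Zhang.
A lower bound on swap regret in extensive-form games.
arXiv preprint, 2024.

\bibitem[FV97]{FV97}
D.~P. Foster and R.~V. Vohra.
Calibrated learning and correlated equilibrium.
\emph{Games Econom. Behav.}, 21, 1997.

\bibitem[GK18]{GK18}
A.~Ganor and Karthik C.~S.
Communication complexity of correlated equilibrium with small support.
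In \emph{Proc. APPROX}, 2018.

\bibitem[GPW20]{GPW20}
M.~G\"o\"os, T.~Pitassi, and T.~Watson.
Query-to-communication lifting for BPP.
\emph{SIAM J. Comput.}, 49(4), 2020.

\bibitem[GR16]{GR16}
P.~W. Goldberg and A.~Roth.
Bounds for the query complexity of approximate equilibria.
\emph{ACM Trans. Econ. Comput.}, 4(4), 2016.

\bibitem[GR18]{GR18}
M.~G\"o\"os and A.~Rubinstein.
Near-optimal communication lower bounds for approximate Nash equilibria.
In \emph{Proc. FOCS}, 2018.

\bibitem[HM00]{HM00}
S.~Hart and A.~Mas-Colell.
A simple adaptive procedure leading to correlated equilibrium.
\emph{Econometrica}, 68(5), 2000.

\bibitem[HM10]{HM10}
S.~Hart and Y.~Mansour.
How long to equilibrium? The communication complexity of uncoupled equilibrium
procedures.
\emph{Games Econom. Behav.}, 69(1), 2010.

\bibitem[HS89]{HS89}
S.~Hart and D.~Schmeidler.
Existence of correlated equilibria.
\emph{Math. Oper. Res.}, 14(1), 1989.

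\bibitem[KS17]{KS17}
Y.~K. Ko and A.~Schvartzman.
Bounds for the communication complexity of two-player approximate correlated
equilibria.
\emph{Electronic Colloquium on Computational Complexity}, 2017.

\bibitem[LMM03]{LMM03}
R.~J. Lipton, E.~Markakis, and A.~Mehta.
Playing large games using simple strategies.
In \emph{Proc. ACM EC}, 2003.

\bibitem[NM90]{NM90}
R.~F. Nau and K.~F. McCardle.
Coherent behavior in noncooperative games.
\emph{J. Econom. Theory}, 50(2), 1990.

\bibitem[PR24]{PR24}
B.~Peng and A.~Rubinstein.
Fast swap regret minimization and applications to approximate correlated
equilibria.
In \emph{Proc. STOC}, 2024.

\end{thebibliography}
}

\end{document}
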